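\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm,fullpage}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\title{Representations of quadratic forms by matrices of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ and $G$ be positive definite integer matrices of orders $s$ and $m$, with $A$ fixed. We prove an analogue of Siegel's formula for the solutions of $X^TAX=G$ in which every entry of $X$ is a prime up to sign, and we deduce a local-global principle. The results hold for all $A$ when $s\ge 3m+6$, and for diagonal $A$ when $s\ge 2m+3$. They apply to every reduced $G$ whose minimum exceeds $\exp((\log\det G)^\delta)$. For $m=1$, the diagonal case contains Hua's theorem on five squares of primes. For diagonal $A$ we also show that almost all admissible $G$ are represented when $s\ge m+2$, which is the least $s$ for which a positive proportion of forms can be represented.
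\end{abstract}

\maketitle

\section{Introduction}

In 1938, Hua \cite{Hua38} proved that every large $n\equiv5\pmod{24}$ is a sum of five squares of primes, and that three squares of primes suffice for almost all $n$ satisfying the relevant congruences. Forms that are not diagonal were reached much later. Liu \cite{Liu} treated a wide class of forms in ten prime variables, Zhao \cite{Zhao} all nonsingular indefinite forms in nine, and Green \cite{Green} generic forms in eight.

In the arithmetic theory of quadratic forms, representing a number is the first case of representing one form by another. Let $A$ and $G=(g_{jk})$ be positive definite symmetric integer matrices of orders $s$ and $m$. One asks for $s\times m$ integer matrices $X$ with
\begin{equation}\label{main}
A[X]:=X^TAX=G.
\end{equation}
Siegel \cite{Si35} evaluated the number of solutions on average over the genus of $A$. For an individual $A$ and $s\ge2m+3$, Raghavan \cite{Ra} obtained an asymptotic formula when the successive minima of $G$ are comparable, and Hsia, Kitaoka and Kneser \cite{HKK} proved the local-global principle when the minimum of $G$ is large. Dietmann and Harvey \cite{DH} applied the circle method to forms with minima of different sizes. Ellenberg and Venkatesh \cite{EV} reached bounded codimension $s-m$ by ergodic methods, under additional local hypotheses.

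We study \eqref{main} when $X$ is a \emph{prime matrix}, meaning that $|x_{ij}|$ is prime for all $i,j$. If $A$ is the identity, this asks us to write $G$ as a sum of $s$ squares of linear forms with prime coefficients. For $m\ge2$, the only earlier results known to us come from the theory of general systems of equations in primes, initiated by Cook and Magyar \cite{CM}. That theory builds on the work of Birch \cite{Bi}. The system \eqref{main} has $r=m(m+1)/2$ equations, and Birch's condition for integer solutions already reads $s-m+1>2r(r+1)$, which forces $s\gg m^4$. We assume only that
\begin{equation}\label{range}
s\ge3m+6,\qquad\text{or}\qquad A\text{ is diagonal and }s\ge2m+3.
\end{equation}

Call $G$ \emph{admissible} if, for every prime $p$, equation \eqref{main} has a solution with all entries in $\Z_p^\times$. Put
\[
N=\max_j g_{jj},\qquad D=\operatorname{diag}\big(g_{11}^{1/2},\dots,g_{mm}^{1/2}\big).
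\]
For $0<\delta<1$, call $G$ \emph{$\delta$-regular} if
\begin{equation}\label{regular}
\det G\ge\delta\,g_{11}\cdots g_{mm}\qquad\text{and}\qquad \min_j\log g_{jj}\ge(\log N)^\delta .
\end{equation}
The first condition holds for all Minkowski-reduced forms once $\delta$ is small in terms of $m$. The second allows the diagonal entries to have very different orders of magnitude.

\begin{thm}\label{thm1}
Fix $A$, $m$ and $\delta$, and assume \eqref{range}. Then \eqref{main} has a solution in prime matrices for every admissible $\delta$-regular $G$ with $N$ sufficiently large. If, moreover, $D^{-1}GD^{-1}=A[Y]$ for a real matrix $Y$ whose entries are all at least $\delta$, then the entries of the solution can be taken positive.
\end{thm}

Thus, for sums of squares, prime coefficients require no more variables than the theorems of Raghavan and of Hsia, Kitaoka and Kneser require for integer coefficients. For $m=1$, the bounds in \eqref{range} are nine and five. The new cases are those with $m\ge2$.

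Theorem \ref{thm1} comes from an asymptotic formula. For a positive definite real matrix $H$ of order $m$, let $\mu_H$ be the measure on $\{Y\in\R^{s\times m}:A[Y]=H\}$ defined by $dY=d\mu_H\,dH$, where $dH=\prod_{j\le k}dh_{jk}$. Put $J(w;H)=\int w\,d\mu_H$. The total mass is Siegel's real density
\[
J(1;H)=(\det A)^{-m/2}(\det H)^{(s-m-1)/2}\prod_{j=0}^{m-1}\frac{\pi^{(s-j)/2}}{\Gamma((s-j)/2)} .
\]
We also set $\mathfrak S(G)=\prod_p\sigma_p(G)$, where
\[
\sigma_p(G)=\lim_{k\to\infty}\frac{p^{rk}}{\phi(p^k)^{sm}}\,
\#\big\{X\bmod p^k:\ p\nmid x_{ij}\text{ for all }i,j,\ \ A[X]\equiv G\ (\mathrm{mod}\ p^k)\big\}.
\]
Let $\lambda(n)=\log|n|$ if $|n|$ is prime and $\lambda(n)=0$ otherwise, and write $\lambda(X)=\prod_{i,j}\lambda(x_{ij})$.

\begin{thm}\label{thm2}
Assume \eqref{range}. Fix $\delta$, a number $C>0$ and a smooth function $w$ on $\R^{s\times m}$. For all $\delta$-regular $G$ with $N$ large,
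\[
\sum_{A[X]=G}w(XD^{-1})\lambda(X)=(\det D)^{s-m-1}\Big(\mathfrak S(G)J(w;D^{-1}GD^{-1})+O\big((\log N)^{-C}\big)\Big).
\]
If $G$ is admissible, then $1\ll\mathfrak S(G)\ll1$. There is an integer $K=K(A,m)$ such that admissibility depends only on $G$ modulo $K$.
\end{thm}

As an example, let $A$ be the identity and let $s\ge2m+3$ be a power of two. Taking $m$ columns of a Hadamard matrix shows that $sI_m$ is admissible. Hence, for every large $n\equiv s\pmod K$, there are $m$ mutually orthogonal vectors in $\Z^s$ of length $\sqrt n$ whose coordinates are all primes up to sign.

Our last result corresponds to Hua's theorem on three squares.

\begin{thm}\label{thm3}
Suppose that $s\ge m+3$, or that $A$ is diagonal and $s\ge m+2$. Fix $0<\delta<1$, and let $P_1,\dots,P_m$ tend to infinity subject to $\min_j\log P_j\ge(\max_j\log P_j)^\delta$. Let $\mathcal G$ be the set of positive definite integer matrices $G$ with
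\[
P_j^2\le g_{jj}\le2P_j^2\quad(1\le j\le m),\qquad\det G\ge\delta\,g_{11}\cdots g_{mm}.
\]
Then \eqref{main} is soluble in prime matrices for all but $o(\#\mathcal G)$ of the admissible $G\in\mathcal G$, and for a positive proportion of all $G\in\mathcal G$.
\end{thm}

The bound $m+2$ in the last assertion is best possible. Indeed, $\#\mathcal G\asymp(P_1\cdots P_m)^{m+1}$, while there are only $o((P_1\cdots P_m)^s)$ prime matrices of the relevant size.

\begin{notation}
We write $e(x)=e^{2\pi ix}$, and $\|x\|$ is the distance from $x$ to the nearest integer. For $\alpha=(\alpha_{jk})_{1\le j\le k\le m}$, a symmetric matrix $G$ and $x\in\Z^m$, put
\[
\alpha\cdot G=\sum_{j\le k}\alpha_{jk}g_{jk},\qquad\alpha[x]=\sum_{j\le k}\alpha_{jk}x_jx_k .
\]
The order of $\theta\in(\Q/\Z)^r$ is denoted by $q(\theta)$. Implied constants may depend on $A$, $m$, $\delta$, $\eps$ and any other data described as fixed.
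\end{notation}

\section{Outline of the method}\label{outline}

We concentrate on Theorem \ref{thm2}. Let $L$ be large and let $P_1,\dots,P_m$ satisfy
\begin{equation}\label{sizes}
\tfrac12L^\delta\le\log P_j\le L .
\end{equation}
Put $D=\operatorname{diag}(P_1,\dots,P_m)$ and $\Pi=P_1\cdots P_m$. For Theorem \ref{thm2} we take $P_j=g_{jj}^{1/2}$ and $L=\log N$. Then $D^{-1}GD^{-1}$ lies in a fixed compact set $\mathcal K$ of positive definite matrices. We say that a matrix with $m$ columns has \emph{size $O(\mathbf P)$} if its $j$th column is $O(P_j)$ for every $j$.

The first step is to find, inside $\Q^s$, subspaces on which both the form and the primality conditions split. We use successive orthogonalization, as in Brauer \cite{Br}, while keeping the supports disjoint. Let $e_1$ be the first coordinate vector.

\begin{lemma}\label{split}
Under \eqref{range}, there are subspaces $\mathcal U_1,\mathcal U_2\subset\Q^s$ of dimension $m+1$ such that $\Q e_1$, $\mathcal U_1$ and $\mathcal U_2$ are mutually orthogonal for $A$ and are supported on disjoint sets of coordinates.
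\end{lemma}

\begin{proof}
If $A$ is diagonal, take coordinate subspaces. In general, consider the vectors supported on the $m+2$ coordinates $2,\dots,m+3$. Orthogonality to $e_1$ is one linear condition, so we can choose $\mathcal U_1$ among them. On the $2m+3$ coordinates $m+4,\dots,3m+6$, orthogonality to $e_1$ and $\mathcal U_1$ imposes $m+2$ conditions. This leaves room for $\mathcal U_2$.
\end{proof}

Let $U_i$ be an $s\times(m+1)$ matrix whose columns form a basis of $\mathcal U_i\cap\Z^s$. We call an $s\times m$ matrix $X$ \emph{generic} if $U_1^TAX$ and $U_2^TAX$ both have rank $m$. Equivalently, $\Phi(X)\ne0$, where
\[
\Phi(X)=\prod_{i=1}^2\det\big((U_i^TAX)^T(U_i^TAX)\big).
\]
The first $m$ columns of $U_1+U_2$ form a generic matrix, so $\Phi$ is not the zero polynomial. Also $\Phi(XT)=(\det T)^4\Phi(X)$ for every $m\times m$ matrix $T$.

Fix $E\ge0$. By a \emph{weight of class $E$} we mean a smooth function $w$, supported in a fixed compact set of real $s\times m$ matrices of rank $m$, whose derivatives of each order $k\ge0$ are $O_k(L^{Ek})$. Let $\nu$ be either $\lambda$ or the constant function $1$, and define
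\[
F(\alpha)=\sum_{X\text{ generic}}w(XD^{-1})\nu(X)e(\alpha\cdot A[X]),\qquad
R_\nu(G;w)=\int_{(\R/\Z)^r}F(\alpha)e(-\alpha\cdot G)\,d\alpha .
\]
Thus $R_\nu(G;w)$ is a weighted count of the generic solutions of \eqref{main}.

Let $Q=L^B$, where $B$ is a large constant. The set $\mathfrak M$ of major arcs is the union, over $\theta$ with $q(\theta)\le Q$, of the boxes
\[
|\alpha_{jk}-\theta_{jk}|\le Q/(P_jP_k)\qquad(j\le k).
\]
These boxes are disjoint by \eqref{sizes}. Let $\mathfrak m$ be the complement of $\mathfrak M$. Let $W_\nu(\theta)$ be the mean of $e(\theta\cdot A[X])$ over the matrices $X$ modulo $q(\theta)$, with the entries restricted to reduced residues if $\nu=\lambda$. Put
\[
\mathfrak S_\nu(G,Q)=\sum_{q(\theta)\le Q}W_\nu(\theta)e(-\theta\cdot G).
\]
In the following propositions $C>0$ is fixed and $w$ is a weight of class $E$.

\begin{proposition}\label{minor}
Assume \eqref{range}. If $B$ is sufficiently large, then
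$\int_{\mathfrak m}|F(\alpha)|\,d\alpha\ll\Pi^{s-m-1}L^{-C}$.
\end{proposition}

\begin{proposition}\label{major}
If $B>E$, then
\[
\int_{\mathfrak M}F(\alpha)e(-\alpha\cdot G)\,d\alpha
=\Pi^{s-m-1}\big(\mathfrak S_\nu(G,Q)J(w;D^{-1}GD^{-1})+O(L^{-C})\big).
\]
\end{proposition}

\begin{proposition}\label{series}
Let $s\ge2m+3$. Then $\mathfrak S_\nu(G,Q)\ll1$ and $\mathfrak S_\lambda(G,Q)=\mathfrak S(G)+O(Q^{-1/3})$. Moreover, the last two assertions of Theorem \ref{thm2} hold.
\end{proposition}

\begin{proposition}\label{degenerate}
Assume \eqref{range} and $D^{-1}GD^{-1}\in\mathcal K$. Then \eqref{main} has $O(\Pi^{s-m-1}L^{-C})$ integer solutions that are not generic.
\end{proposition}

To deduce Theorem \ref{thm2}, multiply $w$ by a fixed weight of class $0$ that equals $1$ on $\{Y:A[Y]\in\mathcal K\}$. This changes neither side of the formula. Propositions \ref{minor}--\ref{series} then evaluate the contribution of the generic solutions. Since $\lambda(X)\ll L^{sm}$, Proposition \ref{degenerate} disposes of the others.

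The main ingredient in Proposition \ref{minor} is a mean value estimate for blocks of $m+1$ rows that is uniform in the relative sizes of the $P_j$. We prove it first.

\section{A mean value estimate}

\begin{lemma}\label{mean}
Let $M$ be a fixed positive definite symmetric integer matrix of order $t=m+1$. The number of pairs $X,Y$ of $t\times m$ integer matrices of rank $m$ and size $O(\mathbf P)$ with $M[X]=M[Y]$ is $O(\Pi^{t}L^{t})$.
\end{lemma}

The rank condition cannot be dropped. By Cauchy's inequality, there are $\gg(P_2\cdots P_m)^{t+1}$ pairs with zero first columns, and this may be far larger than $\Pi^t$. This is why we separated the generic solutions.

Equip $\Z^{2t}$ with the even unimodular form
\[
\langle(u,v),(u',v')\rangle=u\cdot v'+u'\cdot v\qquad(u,v,u',v'\in\Z^t).
\]
By an \emph{isotropic lattice} we mean a primitive sublattice of rank $t$ on which this form vanishes identically. Lengths and successive minima refer to the Euclidean norm. We count isotropic lattices by the unfolding argument behind Siegel's mean value theorem \cite{Si45}. Related counts by height appear in Schmidt \cite{Sch} and in Franke, Manin and Tschinkel \cite{FMT}.

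\begin{lemma}\label{lattices}
Let $1\le\ell_1\le\dots\le\ell_t$. The number of isotropic lattices whose $i$th successive minimum lies in $[\ell_i,2\ell_i)$ for every $i$ is
\[
\ll(\ell_1\cdots\ell_t)^{t-1}\prod_{j<i}\frac{\ell_j}{\ell_i}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal V$ be the set of real $2t\times t$ matrices of rank $t$ whose columns span a totally isotropic subspace. Let $\mathcal O$ be the real orthogonal group of the form and $\Gamma$ its subgroup of integer matrices. By Witt's theorem, $\mathcal O$ acts transitively on $\mathcal V$. The stabilizer of $V_0=\binom{I}{0}$ is
\[
\mathcal N=\left\{\begin{pmatrix}I&S\\0&I\end{pmatrix}:S^T=-S\right\},
\]
and $\mathcal N/(\mathcal N\cap\Gamma)$ is compact.

Every basis $b_1,\dots,b_t$ of an isotropic lattice lies in the orbit $\Gamma V_0$. Indeed, primitivity and unimodularity give integer vectors $c_j$ with $\langle b_i,c_j\rangle=\delta_{ij}$. The integer vectors
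\[
c_j'=c_j-\tfrac12\langle c_j,c_j\rangle b_j-\sum_{i<j}\langle c_i,c_j\rangle b_i
\]
satisfy the same relations and span a totally isotropic subspace. Hence the matrix with columns $b_1,\dots,b_t,c_1',\dots,c_t'$ belongs to $\Gamma$.

The map sending a $2t\times t$ matrix to its Gram matrix for $\langle\,,\rangle$ is a submersion along $\mathcal V$. Dividing Lebesgue measure by this map gives an $\mathcal O$-invariant measure $\mu$ on $\mathcal V$. A matrix $T\in GL_t(\R)$ acts on $2t\times t$ matrices with Jacobian $|\det T|^{2t}$ and on symmetric matrices with Jacobian $|\det T|^{t+1}$. Therefore
\begin{equation}\label{scaling}
\mu(\Omega T)=|\det T|^{t-1}\mu(\Omega).
\end{equation}

Fix a compact neighbourhood $\mathcal B$ of the identity in $\mathcal O$ that maps injectively to $\mathcal O/\Gamma$. For any compact $\Omega\subset\mathcal V$,
\begin{align}
\operatorname{vol}(\mathcal B)\,\#(\Gamma V_0\cap\Omega)
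&\le\int_{\mathcal B}\sum_{\gamma\in\Gamma/(\mathcal N\cap\Gamma)}1_{\mathcal B\Omega}(g\gamma V_0)\,dg\notag\\
&\le\int_{\mathcal O/(\mathcal N\cap\Gamma)}1_{\mathcal B\Omega}(gV_0)\,dg\ll\mu(\mathcal B\Omega).\label{unfold}
\end{align}
The last step uses the compactness of $\mathcal N/(\mathcal N\cap\Gamma)$ and the uniqueness of the invariant measure on $\mathcal O/\mathcal N$.

By Minkowski's theory, each lattice to be counted has covolume $\asymp\ell_1\cdots\ell_t$ and a basis with $|b_i|\asymp\ell_i$. Replacing $b_i$ by $b_i+\sum_{j<i}k_{ij}b_j$, with integers $|k_{ij}|\le\ell_i/\ell_j$, gives at least $\prod_{j<i}\ell_i/\ell_j$ bases. All of them lie in $\Omega_0T$, where $T=\operatorname{diag}(\ell_1,\dots,\ell_t)$ and $\Omega_0$ is a fixed compact subset of $\mathcal V$. By \eqref{scaling} and \eqref{unfold}, the set $\Omega_0T$ contains $O((\ell_1\cdots\ell_t)^{t-1})$ points of $\Gamma V_0$. The lemma follows.
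\end{proof}

\begin{proof}[Proof of Lemma \ref{mean}]
We may assume that $P_1\le\dots\le P_m$. The injective linear map $z(x,y)=(x-y,\,M(x+y))$ satisfies
\[
\langle z(x,y),z(x',y')\rangle=2x^TMx'-2y^TMy'.
\]
Let $x_j,y_j$ be the columns of a pair $X,Y$ to be counted. Define $n_X\in\Z^t$ by $n_X\cdot v=\det(X\,|\,v)$, and put $x_t=(\det M)M^{-1}n_X$. Then $x_j^TMx_t=0$ for $j\le m$. By the Cauchy--Binet formula,
\[
x_t^TMx_t=\det M\,\det M[X]>0 .
\]
Define $y_t$ in the same way from $Y$. The vectors $z_j=z(x_j,y_j)$, $1\le j\le t$, are then linearly independent and span a totally isotropic subspace. Its integer points form an isotropic lattice $\mathcal L$.

Choose powers of two $\ell_i$ so that the successive minima of $\mathcal L$ lie in $[\ell_i,2\ell_i)$. Since $|z_j|\ll P_j$ for $j\le m$ and $|z_t|\ll\Pi$, we have $\ell_j\ll P_j$ for $j\le m$ and $\ell_t\ll\Pi$. So there are $O(L^t)$ possible tuples $(\ell_i)$.

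The pair $X,Y$ is determined by $z_1,\dots,z_m$. Given $\mathcal L$, there are $O(\prod_{i\le t}\max(1,P_j/\ell_i))$ choices for $z_j$. By Lemma \ref{lattices}, each tuple $(\ell_i)$ therefore contributes
\[
\ll\prod_{j=1}^m\bigg(\prod_{i\le j}\max(\ell_i,P_j)\prod_{j<i\le t}\frac{\ell_j}{\ell_i}\max(\ell_i,P_j)\bigg).
\]
Each of the $t$ factors belonging to $j$ is at most $\max(\ell_j,P_j)\ll P_j$. The product is thus $O(\Pi^t)$.
\end{proof}

\section{Proof of Theorem \ref{thm2}: The minor arcs}\label{secminor}

We need the following case of Hua \cite[Theorem 10]{Hua65}. For every $\sigma_0>0$ there is $\sigma>0$ such that
\begin{equation}\label{hua}
\sum_{p\le P}e(ap^2/q+\xi p)\ll P(\log P)^{-\sigma_0},
\end{equation}
uniformly for real $\xi$, $(a,q)=1$ and $(\log P)^\sigma<q\le P^2(\log P)^{-\sigma}$.

\begin{lemma}\label{weyl}
For fixed $c,C>0$ there is $B_0$ with the following property. If $\xi\in\R^m$ and
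\[
\bigg|\sum_{|x_1|\le cP_1}\cdots\sum_{|x_m|\le cP_m}\nu(x_1)\cdots\nu(x_m)\,e(\alpha[x]+\xi\cdot x)\bigg|\ge\Pi L^{-C},
\]
then some positive integer $q\le L^{B_0}$ satisfies $\|q\alpha_{jk}\|\le L^{B_0}/(P_jP_k)$ for all $j\le k$.
\end{lemma}

\begin{proof}
Fix $j\le k$ and a large constant $b$. Dirichlet's theorem gives coprime $a,q$ with
\[
1\le q\le P_jP_kL^{-b},\qquad|q\alpha_{jk}-a|\le L^b/(P_jP_k).
\]
It suffices to show that $q\le L^b$, since we can then multiply the $r$ denominators together. Suppose that $q>L^b$, and fix all the variables other than $x_j,x_k$.

If $j<k$, the remaining sum is a bilinear form with kernel $e(\alpha_{jk}x_jx_k)$ and coefficients $O(L)$. By Cauchy's inequality and \cite[Lemma 2.2]{Va}, it is
\[
\ll P_jP_kL^3\Big(\frac1q+\frac1{P_j}+\frac1{P_k}+\frac q{P_jP_k}\Big)^{1/2}\ll P_jP_kL^{3-b/2}.
\]
If $j=k$ and $\nu=1$, Weyl differencing and the same lemma give $O(P_jL^{1-b/2})$.

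If $j=k$ and $\nu=\lambda$, then $|\alpha_{jj}-a/q|\le P_j^{-2}$. Fix any $C'>0$. Partial summation reduces the sum to sums of the form \eqref{hua} with $P\le cP_j$, at the cost of a factor $O(L)$. We estimate these trivially when $P\le P_jL^{-C'}$. For larger $P$, the estimate \eqref{hua} applies with any prescribed $\sigma_0$, provided that $b$ is large enough. By \eqref{sizes}, the sum is then $O(P_jL^{1-C'})$.

In each case, summing trivially over the other variables contradicts the hypothesis once $C'$ and $b$ are large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{minor}]
Choose $c$ so that $w$ is supported in $[-c,c]^{s\times m}$. The Fourier transform of $w$ has $L^1$ norm $O(L^{Esm})$. As $C$ is arbitrary, Fourier inversion allows us to replace $w(XD^{-1})\nu(X)$ by
\begin{equation}\label{product}
\prod_{i,j}\nu(x_{ij})\,1_{|x_{ij}|\le cP_j}\,e(\xi_{ij}x_{ij}),
\end{equation}
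provided that our estimates are uniform in the real numbers $\xi_{ij}$. Call the resulting sum $F^*(\alpha)$.

The lattice $\Z e_1\oplus U_1\Z^{m+1}\oplus U_2\Z^{m+1}$ is primitive in $\Z^s$, because its summands are primitive and have disjoint supports. Fix a complementary lattice. Each integer matrix $X$ can be written uniquely as
\[
X=X_0+e_1y^T+U_1Y_1+U_2Y_2,
\]
where $y,Y_1,Y_2$ are integral and the columns of $X_0$ lie in the complement. If $X$ has size $O(\mathbf P)$, then so do $X_0,Y_1,Y_2$. In particular, only $O(\Pi^{s-2m-3})$ matrices $X_0$ occur.

Fix $X_0$. By orthogonality,
\[
A[X]=A[X_0+e_1y^T]+A[X_0+U_1Y_1]+A[X_0+U_2Y_2]-2A[X_0].
\]
Each row of $X$ depends on at most one of $y,Y_1,Y_2$, so \eqref{product} factors in the same way. Put $M_i=A[U_i]$. The matrix
\[
Z_i=U_i^TAX=U_i^TAX_0+M_iY_i
\]
depends only on $Y_i$, so the condition of being generic factors too. Consequently,
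\begin{equation}\label{factor}
|F^*(\alpha)|\ll L^{sm}\sum_{X_0}|f(\alpha)F_1(\alpha)F_2(\alpha)|,
\end{equation}
where the three factors depend on $X_0$. The sum $f$ runs over the first row of $X$. It has the form in Lemma \ref{weyl}, with $a_{11}\alpha$ in place of $\alpha$. The other two are
\[
F_i(\alpha)=\sum_{Y_i}c_i(Y_i)\,e(\alpha\cdot A[X_0+U_iY_i]),
\]
where $c_i(Y_i)\ll L^{sm}$, and $c_i(Y_i)=0$ unless $Z_i$ has rank $m$ and size $O(\mathbf P)$.

Completing the square gives
\[
A[X_0+U_iY_i]=M_i^{-1}[Z_i]+A[X_0]-M_i^{-1}[U_i^TAX_0].
\]
The map $Y_i\mapsto Z_i$ is injective. Parseval's identity and Lemma \ref{mean}, with $M=(\det M_i)M_i^{-1}$, therefore give
\begin{equation}\label{blocks}
\int_{(\R/\Z)^r}|F_i(\alpha)|^2\,d\alpha\ll\Pi^{m+1}L^{2sm+m+1}.
\end{equation}
By Lemma \ref{weyl}, for any fixed $C'$ and all sufficiently large $B$,
\begin{equation}\label{row}
\sup_{\alpha\in\mathfrak m}|f(\alpha)|\le\Pi L^{-C'}.
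\end{equation}
Now \eqref{factor}--\eqref{row} and Cauchy's inequality yield
\[
\int_{\mathfrak m}|F^*(\alpha)|\,d\alpha\ll\Pi^{s-2m-3}\cdot\Pi\cdot\Pi^{m+1}L^{3sm+m+1-C'}.
\]
Taking $C'$ large proves the proposition.
\end{proof}

\section{Proof of Theorem \ref{thm2}: The major arcs}

\subsection{Proof of Proposition \ref{major}}
Write $\alpha_{jk}=\theta_{jk}+\beta_{jk}/(P_jP_k)$, where $q(\theta)\le Q$ and $|\beta|=\max|\beta_{jk}|\le Q$. Then
\[
\alpha\cdot A[X]=\theta\cdot A[X]+\beta\cdot A[XD^{-1}],\qquad d\alpha=\Pi^{-m-1}d\beta .
\]
Let $C'$ be any fixed number. The nonzero polynomial $\Phi$ has $O(\Pi^s/\min_jP_j)$ integer zeros of size $O(\mathbf P)$. By \eqref{sizes}, including them in $F(\alpha)$ costs $O(\Pi^sL^{-C'})$.

The Siegel--Walfisz theorem and \eqref{sizes} show that, for $q\le Q$ and any interval $\mathcal I\subset[-cP_j,cP_j]$,
\[
\sum_{\substack{n\in\mathcal I\\ n\equiv a\ (\mathrm{mod}\ q)}}\lambda(n)=1_{(a,q)=1}\frac{|\mathcal I|}{\phi(q)}+O(P_jL^{-C'}).
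\]
The corresponding formula for $\nu=1$ is trivial. Split $X$ into residue classes modulo $q(\theta)$ and apply partial summation in each entry. Both steps cost only fixed powers of $L$. As $C'$ is arbitrary, we obtain
\[
F(\alpha)=\Pi^s\big(W_\nu(\theta)I(\beta)+O(L^{-C'})\big),\qquad I(\beta)=\int w(Y)e(\beta\cdot A[Y])\,dY .
\]

The map $Y\mapsto A[Y]$ is a submersion at matrices of rank $m$. Hence the gradient of $\beta\cdot A[Y]$ has length $\gg|\beta|$ on the support of $w$. Integration by parts gives $I(\beta)\ll_k(1+|\beta|L^{-E})^{-k}$ for every $k$. Since $I$ is the Fourier transform of $J(w;\cdot)$ and $B>E$, it follows that
\[
\int_{|\beta|\le Q}I(\beta)e(-\beta\cdot H)\,d\beta=J(w;H)+O(L^{-C'}).
\]
There are at most $Q^{r+1}$ values of $\theta$. The total error is therefore $O(\Pi^{s-m-1}Q^{2r+1}L^{-C'})$, which is acceptable for large $C'$. \qed

\subsection{The complete sums}

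\begin{lemma}\label{gauss}
For $Q\ge1$ we have
\[
\sum_{q(\theta)>Q}|W_\nu(\theta)|\ll Q^{-1/3}\quad\text{if }s\ge2m+3,\qquad
\sum_{q(\theta)>Q}|W_\nu(\theta)|^2\ll Q^{-1/3}\quad\text{if }s\ge m+2 .
\]
\end{lemma}

\begin{proof}
Consider the symmetric bilinear form $b(x,y)=\theta[x+y]-\theta[x]-\theta[y]$ on $\Z^m$, with values in $\Q/\Z$. Let $\Lambda$ be its kernel and $h=h(\theta)=[\Z^m:\Lambda]$. Since $hb=0$, the order $q=q(\theta)$ divides $2h$.

The bilinear form attached to $X\mapsto\theta\cdot A[X]$ is $\sum_ib(x_i,(AY)_i)$, where $x_i$ and $(AY)_i$ denote rows. Its kernel consists of the $Y$ for which every row of $AY$ lies in $\Lambda$, and so it has index at least $h^s(\det A)^{-m}$. By squaring and differencing, the mean of $e(\theta\cdot A[X])$ times any additive character of $X$ modulo $q$ is $O(h^{-s/2})$. By M\"obius inversion, the indicator of the reduced residues modulo $q$ is a combination of additive characters whose coefficients have total absolute value $O(q^\eps)$. Hence, for both choices of $\nu$,
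\begin{equation}\label{W}
W_\nu(\theta)\ll h^{-s/2+\eps}.
\end{equation}

Next we count the $\theta$ with a given $h$. Let $e_1,\dots,e_m$ now be the standard basis of $\Z^m$. The lattice $\Lambda$ has a basis
\[
h_ie_i+\sum_{j<i}c_{ij}e_j\quad(1\le i\le m),\qquad h_1\cdots h_m=h,\quad0\le c_{ij}<h_j .
\]
For given $h_1,\dots,h_m$ there are $\prod_jh_j^{m-j}$ choices of the $c_{ij}$. The values $b(e_i,e_l)$ with $l\le i$ satisfy
\[
h_i\,b(e_i,e_l)=-\sum_{j<i}c_{ij}\,b(e_j,e_l).
\]
Choose them in lexicographic order of $(i,l)$. By symmetry the right side is already known at each step, so there are at most $h_i$ choices. This gives at most $\prod_ih_i^i$ forms $b$ for each $\Lambda$. Finally, $b$ determines $\theta$ up to $2^m$ possibilities. Thus $O(h^{m+\eps})$ values of $\theta$ have $h(\theta)=h$.

By \eqref{W}, the two sums in the lemma are respectively $O(\sum_{h>Q/2}h^{m-s/2+\eps})$ and $O(\sum_{h>Q/2}h^{m-s+\eps})$. Both claims follow.
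\end{proof}

\subsection{Proof of Proposition \ref{series}}
By Lemma \ref{gauss}, the series $\sum_\theta W_\nu(\theta)e(-\theta\cdot G)$ converges absolutely, with tail $O(Q^{-1/3})$. By the Chinese remainder theorem it is an Euler product. For $\nu=\lambda$, orthogonality shows that the factor at $p$ is $\sigma_p(G)$. This proves the first two assertions and the bound $\mathfrak S(G)\ll1$.

The same series shows that $\sigma_p$ is continuous on the space of symmetric matrices over $\Z_p$. It also gives a number $p_0$ with
\begin{equation}\label{largep}
\sum_{p>p_0}\sup|\sigma_p-1|\le\tfrac12 .
\end{equation}
Let $\mathcal A_p=\{A[X]:X\in(\Z_p^\times)^{s\times m}\}$. This set is compact, and $\sigma_p$ vanishes outside it. We claim that $\sigma_p>0$ on $\mathcal A_p$. The argument uses the abundance of isotropic vectors, as in \cite{HKK}.

Let $X_0$ have unit entries and rank $k\le m$ over $\Q_p$. Choose $T\in GL_m(\Q_p)$ with $X_0T=(Y\,|\,0)$, where $Y$ has $k$ columns. These columns lie in a nondegenerate subspace of dimension at most $2k$. Its orthogonal complement has dimension at least $2(m-k)+3$. Every quadratic form in five variables over $\Q_p$ is isotropic, so the complement contains a totally isotropic subspace of dimension $m-k$. Let the columns of $Z$ be a basis of that subspace, and put
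\[
X=(Y\,|\,p^nZ)\,T^{-1}.
\]
Then $X$ has rank $m$ and $A[X]=A[X_0]$. For large $n$ its entries are units. The map $X\mapsto A[X]$ is a submersion at this point, and so the $p$-adic implicit function theorem gives $\sigma_p(A[X_0])>0$.

It follows that $\mathcal A_p=\{\sigma_p>0\}$ is open as well as compact. It is therefore a union of residue classes modulo a power of $p$, and $\sigma_p$ has a positive minimum on it. By \eqref{largep}, the primes $p>p_0$ impose no condition, and $\prod_{p>p_0}\sigma_p(G)\ge\frac12$. The remaining assertions follow. \qed

\section{Proof of Theorem \ref{thm2}: The degenerate solutions}

We prove Proposition \ref{degenerate} by rotating each solution into generic position and then applying the circle method with $\nu=1$.

The real orthogonal group of $A$ acts transitively on the $m$-dimensional subspaces of $\R^s$. It is generated by reflections, so its rational points are dense. Whether a matrix of rank $m$ is generic is an open condition on its column space. Since the Grassmannian is compact, there is a finite set $\mathcal R$ of rational isometries of $A$ such that, for every $X$ of rank $m$, some $\gamma X$ with $\gamma\in\mathcal R$ is generic. Let $d$ be a common denominator for $\mathcal R$.

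Let $X$ be a solution of \eqref{main} that is not generic. It has rank $m$, because $G$ is nonsingular. For some $\gamma\in\mathcal R$, the integer matrix $X'=d\gamma X$ is generic and satisfies
\[
A[X']=d^2G,\qquad\Phi(\gamma^{-1}X'D^{-1})=0 .
\]
Fix a weight $w_0\ge0$ of class $0$ that equals $1$ on $\{Y:A[Y]\in d^2\mathcal K\}$. Fix also a smooth $\psi\ge0$, supported in $[-1,1]$, with $\psi(0)=1$. Then
\[
w_\gamma(Y)=w_0(Y)\,\psi\big(L^E\Phi(\gamma^{-1}Y)\big)
\]
is a weight of class $E$. Put $H=d^2D^{-1}GD^{-1}$. By Propositions \ref{minor}--\ref{series}, the number of solutions that are not generic is at most
\[
\sum_{\gamma\in\mathcal R}R_1(d^2G;w_\gamma)\ll\Pi^{s-m-1}\Big(\max_\gamma J(w_\gamma;H)+L^{-C}\Big).
\]

The substitution $Y=\gamma Y'H^{1/2}$ gives, uniformly for $H\in d^2\mathcal K$,
\[
J(w_\gamma;H)\ll\mu_{I}\{Y':A[Y']=I,\ |\Phi(Y')|\ll L^{-E}\}.
\]
The manifold $A[Y']=I$ is compact, and it is connected because $s>m$. The restriction of $\Phi$ to it is real analytic and not identically zero. Such a function vanishes to bounded order, so the set on which it is at most $\eta$ in absolute value has measure $O(\eta^{\kappa})$ for some $\kappa>0$. Here $\kappa$ does not depend on $E$. Taking $E=C/\kappa$ proves Proposition \ref{degenerate} and completes the proof of Theorem \ref{thm2}. \qed

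\section{The proofs of Theorems \ref{thm1} and \ref{thm3}}

\subsection{Proof of Theorem \ref{thm1}}
The first assertion is Theorem \ref{thm2} with $w=1$, since $\mathfrak S(G)\gg1$ and $J(1;H)\gg1$ on $\mathcal K$.

For the second, let $\mathcal Y$ be the compact set of matrices $Y$ with $A[Y]\in\mathcal K$ and all entries at least $\delta$. Choose a smooth $w\ge0$ that equals $1$ on $\mathcal Y$ and is supported on matrices with positive entries. The function $Y\mapsto J(w;A[Y])$ is continuous and positive on $\mathcal Y$, so it is bounded below there. Theorem \ref{thm2} now gives a solution in positive primes. \qed

\subsection{Proof of Theorem \ref{thm3}}
Take $L=\max_j\log P_j$ and $\nu=\lambda$, and define $D$ and $\Pi$ as in Section \ref{outline}. The present hypothesis on $s$ is enough to construct $\mathcal U_1$ in Lemma \ref{split}. We omit $\mathcal U_2$, and call $X$ generic if $U_1^TAX$ has rank $m$. The proof of Proposition \ref{major} is unaffected. Fix a weight $w\ge0$ of class $0$ with $J(w;D^{-1}GD^{-1})\gg1$ for all $G\in\mathcal G$.

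In \eqref{factor} the factor $F_2$ is now absent, and there are $O(\Pi^{s-m-2})$ matrices $X_0$. For large $B$, Minkowski's inequality, \eqref{blocks} and \eqref{row} give
\[
\int_{\mathfrak m}|F(\alpha)|^2\,d\alpha\ll\Pi^{2s-m-1}L^{-3}.
\]
By Bessel's inequality and Proposition \ref{major}, all but $O(\Pi^{m+1}L^{-1})$ matrices $G\in\mathcal G$ satisfy
\begin{equation}\label{almost}
R_\lambda(G;w)=\Pi^{s-m-1}\big(\mathfrak S_\lambda(G,Q)J(w;D^{-1}GD^{-1})+O(L^{-1})\big).
\end{equation}

It remains to bound the truncated singular series from below. Identify the symmetric matrices over $\widehat\Z=\prod_p\Z_p$ with $\widehat\Z^{\,r}$, and let $\mathbb P$ be Haar probability measure on this group. By Lemma \ref{gauss}, the series
\[
\rho(G)=\sum_\theta W_\lambda(\theta)e(-\theta\cdot G)
\]
converges in $L^2(\mathbb P)$. It is the density of the distribution of $A[X]$ when the entries of $X$ are independent uniformly distributed units. In particular, it is supported on the closed set $\mathcal A=\prod_p\mathcal A_p$, and $\mathbb P(\mathcal A)>0$.

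We claim that $\rho>0$ almost everywhere on $\mathcal A$. For any $y$ we have $\rho=\rho_{>y}\prod_{p\le y}\rho_p$, where $\rho_p$ is the density at $p$ and $\rho_{>y}$ is the joint density at the primes exceeding $y$. A nonsingular $G\in\mathcal A_p$ is the image of a matrix of rank $m$. By the implicit function theorem, $\rho_p$ is bounded below near such a $G$. Thus $\rho_p>0$ almost everywhere on $\mathcal A_p$. Moreover, Lemma \ref{gauss} gives
\[
\mathbb P(\rho_{>y}=0)\le\int|\rho_{>y}-1|^2\,d\mathbb P\ll y^{-1/3}.
\]
Letting $y\to\infty$ proves the claim.

Fix $\eta>0$, and choose $c>0$ with $\mathbb P(\mathcal A\cap\{\rho<4c\})<\eta$. For a positive integer $n$, let $\rho^{(n)}$ be the part of the series with $n\theta=0$, and let $\mathcal A^{(n)}=\mathcal A+n\widehat\Z^{\,r}$. Taking $n$ to be a large factorial, we can arrange that
\[
\mathbb P(\mathcal A^{(n)}\setminus\mathcal A)<\eta,\qquad
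\int|\rho-\rho^{(n)}|^2\,d\mathbb P=\sum_{n\theta\ne0}|W_\lambda(\theta)|^2<\eta c^2 .
\]
Then $\mathcal A^{(n)}\cap\{\rho^{(n)}<3c\}$ is a union of residue classes modulo $n$, of measure less than $3\eta$. It contains $O(\eta\Pi^{m+1})$ elements of $\mathcal G$.

Now average $|\mathfrak S_\lambda(G,Q)-\rho^{(n)}(G)|^2$ over the integer box $|g_{jk}|\le2P_jP_k$, which contains $\mathcal G$. Distinct frequencies differ by at least $Q^{-2}$ in some coordinate. By \eqref{sizes}, the off-diagonal terms contribute $o(1)$, so the average is at most $\eta c^2+o(1)$.

Hence, with $O(\eta\Pi^{m+1})$ exceptions, every $G\in\mathcal G\cap\mathcal A^{(n)}$ satisfies both \eqref{almost} and $\mathfrak S_\lambda(G,Q)\ge2c$. For large $L$, such a $G$ is represented by a prime matrix. The set $\mathcal G\cap\mathcal A^{(n)}$ contains all admissible elements of $\mathcal G$. It has at least $(\mathbb P(\mathcal A)+o(1))\#\mathcal G$ elements, because $\mathcal G$ is equidistributed modulo $n$. Since $\eta$ is arbitrary, both assertions follow. \qed

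\section{Final remarks}

We end with three questions that our argument leaves open.

\begin{enumerate}
\item We have not covered every reduced form with large minimum, as the theorem of Hsia, Kitaoka and Kneser does for integer matrices. The second condition in \eqref{regular} is needed because \eqref{blocks} loses powers of $\log N$. These must be recovered from the distribution of the primes in every column, including the shortest.

\item The gap between $2m+3$ and $3m+6$ comes entirely from Lemma \ref{split}. Theorems \ref{thm1} and \ref{thm2} hold for every positive definite $A$ that admits subspaces as in that lemma. One would like to know whether $s\ge2m+3$ suffices for all $A$.

\item When $A$ is the identity, an admissible $G$ satisfies
\[
g_{jj}\equiv s\ (\mathrm{mod}\ 24),\qquad g_{jk}\equiv s\ (\mathrm{mod}\ 2),\qquad g_{ij}+g_{jk}+g_{ki}\equiv-s\ (\mathrm{mod}\ 4).
\]
The last congruence holds because $4$ divides $(x+y)(x+z)$ for odd $x,y,z$. We have not determined whether these conditions characterize admissibility for all $s\ge2m+3$.
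\end{enumerate}

\end{document}
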